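# The local–global principle for integral Kleinian sphere packings in dimension at least four

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that in every integral Kleinian sphere packing of dimension $n\ge4$, every sufficiently large integer that passes all congruence tests is the bend of a sphere. We make no congruence assumption on the symmetry group and no tangency assumption on the spheres. The same statement is known to be false for circle packings. We also prove it for two classes of three-dimensional packings.

## 1. Introduction

A *packing* of $\mathbb S^n=\mathbb R^n\cup\{\infty\}$ is an infinite family of disjoint open round balls whose union is dense. The *bend* of a ball is the reciprocal of its radius. It is taken to be negative if the ball contains $\infty$, and zero for a half-space. A packing is *integral* if all its bends are integers.

Following Kapovich and Kontorovich [KK], a packing is *Kleinian* if the complement of the union of its balls is the limit set of a geometrically finite group $\Gamma<\operatorname{Isom}(\mathbb H^{n+1})$, called a *symmetry group*. This class contains the Apollonian and Soddy packings and all crystallographic packings [KN]. Integral Kleinian packings exist in every dimension $n\ge 2$ [KK].

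An integer $m$ is *admissible* if, for every $q\ge1$, it is congruent modulo $q$ to some bend.

> **Local–global problem.** In an integral Kleinian packing, is every sufficiently large admissible integer a bend?

### Previous results

For Apollonian circle packings, a positive answer was conjectured by Graham, Lagarias, Mallows, Wilks and Yan [G1] and by Fuchs and Sanden [FS]. Bourgain and Kontorovich [BK] proved that almost all admissible integers are bends. Fuchs, Stange and Zhang [FSZ] extended this to a class of circle packings whose groups contain a congruence Fuchsian subgroup. Haag, Kertzer, Rickards and Stange [HKRS] then disproved the conjecture using reciprocity laws, and further planar counterexamples appear in [S+].

In dimension three, Kontorovich [Ko] proved the principle for Soddy packings. Dias [Di] and Nakamura [Na] proved it for orthoplicial packings. Jones [Jo] has studied the problem for more general Kleinian sphere packings, under hypotheses modelled on the Soddy case.

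These positive results follow an idea of Sarnak and rely on a *congruence* subgroup in the stabiliser of a circle or sphere. The definition of a Kleinian packing does not provide one. I know of no earlier theorem that covers all integral Kleinian packings, or all integral crystallographic packings, in any dimension.

### New results

**Theorem 1.** *Let $\mathcal P$ be an integral Kleinian packing of $\mathbb S^n$, with $n\ge4$.*

1. *There is $Q\ge1$ such that an integer is admissible if and only if it is congruent to a bend modulo $Q$.*
2. *Every sufficiently large admissible integer is a bend. More precisely, for each $\varepsilon>0$, every sufficiently large admissible $m$ is the bend of at least $m^{(n-3)/2-\varepsilon}$ balls.*

A packing is *superintegral* if all bends remain integral under the group generated by the reflections in its spheres.

**Theorem 2.** *Let $\mathcal P$ be an integral Kleinian packing of $\mathbb S^3$. The conclusions of Theorem 1 hold, with at least $m^{1/2-\varepsilon}$ balls of bend $m$, in each of the following cases:*

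- *(a) a symmetry group has a cusp of rank three;*
- *(b) $\mathcal P$ is superintegral and no two of its spheres are tangent.*

Thus the problem is settled in every dimension $n\ge4$. The general three-dimensional case is not settled here, and we do not claim effective thresholds.

### Method

We start from the key idea of [G3]. In augmented curvature-center coordinates, spheres are vectors in a Lorentzian space and the bend is a linear function. The Hasse–Minkowski theory of the resulting rational quadratic form then decides which configurations exist in dimension $n$.

We apply that theory to the orthogonal complement of one sphere. For $n\ge4$ it forces $\Gamma$ to contain a group of translations of rank $n-1$. Each conjugate of this group gives a quadratic polynomial whose values are bends. (Parabolic elements were used to produce bends already in [G1].)

The main step is Proposition 8. It shows that for *any* given bend $b$, some conjugate gives a polynomial with constant term $b$ whose linear part is primitive up to a factor that is bounded independently of $b$. Such polynomials fill out the progression $b \bmod Q$, for a single modulus $Q$.

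## 2. A theorem on thin orbits

Let $V$ be a rational quadratic space whose bilinear form $\langle\, ,\rangle$ has signature $(n+1,1)$, with $n\ge3$. For vectors $x,x'$, define the skew operator
$$(x\wedge x')y=\langle x,y\rangle x'-\langle x',y\rangle x .$$
For a nonzero null vector $\xi$ and $t\in\xi^\perp$, let $E(\xi,t)=\exp(\xi\wedge t)$. Explicitly,
$$E(\xi,t)y=y+\langle\xi,y\rangle t-\langle t,y\rangle\xi-\tfrac12\langle t,t\rangle\langle\xi,y\rangle\xi. \tag{1}$$
These maps are the Euclidean translations when $\xi$ is placed at infinity. They satisfy
$$E(\xi,t)E(\xi,t')=E(\xi,t+t'),\qquad gE(\xi,t)g^{-1}=E(g\xi,gt)\quad(g\in O(V)).$$

**Theorem 3.** *Let $L\subset V$ be a full lattice, and let $\Gamma<O(L)$ be a group whose Zariski closure contains $SO(V)$. Suppose that $\Gamma$ contains $E(\xi,t_1),\dots,E(\xi,t_r)$, where $r\ge3$, the vector $\xi\in V$ is nonzero and null, and $t_1,\dots,t_r\in\xi^\perp$ are linearly independent modulo $\xi$. Let $v\in V$ be a nonzero null vector with $\langle v,L\rangle\subset\mathbb Z$.*

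*Then there is $Q\ge1$ with the following property. Let $w\in L$ satisfy $\langle w,w\rangle=1$, and suppose that $\langle v,\Gamma w\rangle$ is bounded below. Then for each $\varepsilon>0$, every sufficiently large $m\equiv\langle v,w\rangle\pmod Q$ satisfies*
$$\#\{w'\in\Gamma w:\langle v,w'\rangle=m\}\ \ge\ m^{r/2-1-\varepsilon}.$$

It is essential that $Q$ does not depend on $w$. We deduce Theorems 1 and 2 in §3 and prove Theorem 3 in §§4–6.

## 3. From packings to orbits

A ball with bend $b\neq0$ and center $x$ has augmented curvature-center coordinates
$$w=(\bar b,b,bx)\in\mathbb R^{n+2},\qquad \bar b=b|x|^2-1/b .$$
Half-spaces are obtained as limits. Give $\mathbb R^{n+2}$ the quadratic form $|z|^2-\bar b b$ in coordinates $(\bar b,b,z)$. Every ball then has $\langle w,w\rangle=1$, and its bend is $\langle v,w\rangle$, where $v=(-2,0,\dots,0)$ is null. The Möbius group acts linearly on these coordinates, as the orthochronous group $O^+(n+1,1)$ [G3, §3 and Appendix].

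Let $\mathcal P$ be an integral Kleinian packing, with $n\ge3$, and let $\Gamma$ be a symmetry group. The balls are the components of the complement of the limit set, so $\Gamma$ permutes them. Write $w_B$ for the vector of a ball $B$ and $\Gamma_B$ for its stabiliser. The next lemma is essentially contained in [KK]; we include a proof.

**Lemma 4.**

1. *Each $\Gamma_B$ is a lattice in the stabiliser of $w_B$ in $O^+(n+1,1)$.*
2. *The Zariski closure of $\Gamma$ contains $SO(n+1,1)$.*
3. *The $\mathbb Z$-span $L$ of the vectors $w_B$ is a $\Gamma$-invariant full lattice. The form is rational on $V=\mathbb QL$, and $v\in V$.*

*Proof.* (1) Let $C\subset\mathbb H^{n+1}$ be the convex hull of the limit set. By geometric finiteness, some $\delta$-neighbourhood of $C$ has finite volume modulo $\Gamma$. The hyperplane $H_B$ spanned by $\partial B$ lies in $C$.

Let $K_B$ be the set of points in the open half-space over $B$ that are within distance $\delta$ of $H_B$. The sets $K_B$ are pairwise disjoint and are permuted by $\Gamma$. Hence $K_B/\Gamma_B$ has finite volume. That volume is a positive constant times the volume of $H_B/\Gamma_B$, which proves (1).

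(2) By Borel's density theorem, the Zariski closure of $\Gamma_B$ contains $SO(w_B^\perp)$, which acts irreducibly on $w_B^\perp$. The real span of all the ball vectors is $\Gamma_B$-invariant. It contains $w_B$ and a vector not proportional to $w_B$, so it is all of $\mathbb R^{n+2}$.

Choose a basis $w_1,\dots,w_{n+2}$ of ball vectors, with dual basis $e_1,\dots,e_{n+2}$. Each $e_i\wedge e_j$ lies in $\mathfrak{so}(w_k^\perp)$ for any $k\ne i,j$. So the Lie algebra of the Zariski closure is all of $\mathfrak{so}(n+1,1)$.

(3) By (2), $\Gamma v$ spans $\mathbb R^{n+2}$. Integrality of the packing gives $\langle\Gamma v,L\rangle\subset\mathbb Z$. Thus $L$ is discrete, and since it spans, it is a full lattice.

By (2), the $\Gamma$-invariant symmetric bilinear forms make up a line. In a basis of $L$, this line is defined by rational linear equations. So our form is a real multiple of a rational one, and $\langle w_B,w_B\rangle=1$ shows that it is rational. Finally, $\langle v,L\rangle\subset\mathbb Z$ gives $v\in V$. ∎

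**Proof of Theorem 1, assuming Theorem 3.** Fix a ball $B$. The rational space $w_B^\perp$ is indefinite of dimension $n+1\ge5$. By Meyer's theorem, a consequence of Hasse–Minkowski, it contains a nonzero null vector $\xi$. Choose $t_1,\dots,t_{n-1}\in V$ orthogonal to both $\xi$ and $w_B$, and independent modulo $\xi$.

The maps $E(\xi,t_i)$ fix $w_B$. By (1), they preserve $L$ once the $t_i$ are replaced by suitable integer multiples. They then lie in the discrete group
$$\{g\in O^+(n+1,1):gL=L,\ gw_B=w_B\}.$$
This group contains the lattice $\Gamma_B$, necessarily with finite index. After passing to further multiples, we therefore have $E(\xi,t_i)\in\Gamma$.

At most one bend is negative. So Theorem 3 applies to every ball vector, with $r=n-1$ and one modulus $Q$. Choose one ball for each residue class modulo $Q$ that contains a bend. Applying Theorem 3 to these finitely many balls shows that every large $m$ in these classes is the bend of at least $m^{(n-3)/2-\varepsilon}$ balls.

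Every admissible integer lies in one of these classes. Conversely, if $m$ lies in one of them and $q\ge1$, then $m+jqQ$ is a bend for large $j$. So $m$ is admissible. ∎

**Proof of Theorem 2, assuming Theorem 3.** (a) By Bieberbach's theorem, the cusp stabiliser contains three independent translations $E(\xi,t_i)$, a priori with real $\xi$ and $t_i$. Their logarithms $\xi\wedge t_i$ are rational operators.

The image of $(\xi\wedge t_1)^2$ is $\mathbb R\xi$, so after rescaling we may take $\xi\in V$. Choose $y\in V$ with $\langle\xi,y\rangle=1$, and replace $t_i$ by the rational vector $(\xi\wedge t_i)y$. This changes $t_i$ only by a multiple of $\xi$. The preceding proof now applies with $r=3$.

(b) By the Classification Theorem of [KK], the group $\widetilde\Gamma$ generated by $\Gamma$ and the reflections in the spheres is a non-cocompact lattice. The convex hull $C$ is the complement of the open half-spaces over the balls, and its images under the reflection group cover $\mathbb H^4$. If $\Gamma$ had no cusp, then $C/\Gamma$ would be compact and $\widetilde\Gamma$ would be cocompact. So $\Gamma$ has a cusp.

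Move this cusp to $\infty$. By geometric finiteness, its stabiliser acts cocompactly on the rest of the limit set. If its rank were less than three, the limit set would lie in a slab. The two half-spaces outside the slab would then lie in balls of the packing. These balls do not contain $\infty$, so they would be two distinct half-spaces, tangent at $\infty$. This is excluded by hypothesis. The rank is therefore three, and (a) applies. ∎

## 4. Quadratic polynomials with almost primitive linear part

Let $r\ge3$, and let $S$ be a positive definite symmetric integer $r\times r$ matrix with determinant $\Delta$. Consider
$$P(x)=b+\lambda\cdot x+A\,x^{T}Sx,\qquad b,A\in\mathbb Z,\quad A>0,\quad\lambda\in\mathbb Z^r .$$
Its minimum over $\mathbb R^r$ is
$$\mu=b-\frac{\lambda^TS^{-1}\lambda}{4A}. \tag{2}$$
Put $D(m)=4A\Delta^2(m-\mu)$. This is a linear polynomial in $m$ with integer coefficients.

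**Proposition 5.** *Suppose that $\gcd(\lambda_1,\dots,\lambda_r)$ divides the positive integer $c$. There is a finite set $T$ of positive integers, empty if $r\ge4$, with the following property. For each $\varepsilon>0$, the equation $P(x)=m$ has at least $m^{r/2-1-\varepsilon}$ solutions $x\in\mathbb Z^r$ whenever $m$ is sufficiently large and*
$$m\equiv b\pmod{2\Delta c^3},\qquad D(m)\notin\{\tau y^2:\tau\in T,\ y\in\mathbb Z\}.$$

Note that the modulus does not involve $A$.

*Proof.* Implied constants may depend on $P$, $c$ and $\varepsilon$. Write $D=D(m)$. The substitution $y=2A\Delta x+\Delta S^{-1}\lambda$ turns $P(x)=m$ into
$$y^TSy=D, \tag{3}$$
with $y$ in a fixed coset of $2A\Delta\,\mathbb Z^r$ in $\mathbb Z^r$.

The theta series of this coset is a modular form of weight $r/2$ on some $\Gamma_1(N)$ [Sh1]. It is the sum of an Eisenstein series and a cusp form $\sum a(k)e^{2\pi ikz}$. The Siegel–Weil formula for lattice cosets ([vB], [Sh2]; see also [KaK, §1]) expresses the Eisenstein coefficients as products of local densities. This gives
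$$\#\{x\in\mathbb Z^r:P(x)=m\}=C_P\,D^{r/2-1}\prod_p\sigma_p(m)+a(D). \tag{4}$$
Here $C_P>0$, the product is taken in increasing order of $p$, and
$$\sigma_p(m)=\lim_{k\to\infty}p^{-k(r-1)}\#\{x\bmod p^k:P(x)\equiv m \pmod{p^k}\}.$$

*Step 1: the cusp form.* We claim that $a(D)\ll D^{r/2-1-\eta}$ for some $\eta>0$, provided that for $r=3$ we exclude finitely many square classes.

For $r\ge5$ this follows from Hecke's bound $a(D)\ll D^{r/4}$. For $r=4$ it follows from the Eichler–Deligne bound $a(D)\ll D^{1/2+\varepsilon}$ in weight two.

For $r=3$, decompose the cusp form according to characters, and split off its projection onto the unary theta series. That projection is supported on finitely many square classes, and these define $T$. It remains to bound the coefficients $a'(k)$ of a form in $S_{3/2}(N,\chi)$ that is orthogonal to the unary theta series. We use two published facts.

- For fixed $j$ and squarefree $t$, we have $a'(tj^2)\ll_j t^{13/28+\varepsilon}$ ([Du], [DS]).
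- For squarefree $t$, the Shimura lift $F_t$ has coefficients
$$A_t(j)=\sum_{d\mid j}\chi(d)\left(\frac{-t}{d}\right)a'(tj^2/d^2).$$
It is a cusp form in the space $S_2(\Gamma_1(N))$, which does not depend on $t$. This is due to Shimura, Niwa, Cipra, Kojima and Sturm; see [KaK, §2.2].

A form in that finite-dimensional space is determined by a fixed number of initial coefficients. So $F_t$ has norm $\ll t^{13/28+\varepsilon}$, and the Eichler–Deligne bound gives $A_t(j)\ll t^{13/28+\varepsilon}j^{1/2+\varepsilon}$ for all $j$. Möbius inversion now gives $a'(k)\ll k^{13/28+\varepsilon}$ for all $k$. Since $13/28<1/2$, the claim follows.

*Step 2: the local densities.* Assume that $m\equiv b\pmod{2\Delta c^3}$.

(i) Let $p\mid2\Delta c$, and put $e=\operatorname{ord}_pc$. Then $m\equiv b\pmod{p^{2e+1}}$. Some $\lambda_i$, say $\lambda_1$, has valuation at most $e$. For any $x_2,\dots,x_r\in p^{2e+1}\mathbb Z_p$, Hensel's lemma, started at $x_1=0$, gives a solution of $P(x)=m$. Hence $\sigma_p(m)\ge p^{-(2e+1)(r-1)}$.

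(ii) Let $p\nmid2\Delta c$ and $p\mid A$. Then $P$ is a nonconstant linear polynomial modulo $p$, so $\sigma_p(m)=1$.

(iii) Let $p\nmid2A\Delta c$. The substitution leading to (3) is invertible over $\mathbb Z_p$, and every nonzero solution of (3) modulo $p$ is nonsingular. The standard point counts for nondegenerate quadrics over $\mathbb F_p$ give $\sigma_p(m)\ge1-1/p$. When $p\nmid D$, they give more:
$$\sigma_p(m)\ge1-p^{-2}\quad(r\ge4),\qquad\quad \sigma_p(m)=1+\frac1p\left(\frac{-\Delta D}{p}\right)\quad(r=3).$$

Cases (i) and (ii) involve a fixed finite set of primes, and $\prod_{p\mid D}(1-1/p)\gg D^{-\varepsilon}$. For $r=3$ we also use Siegel's bound $L(1,\psi)\gg D^{-\varepsilon}$ for the nonprincipal real character $\psi=\left(\frac{-4\Delta D}{\cdot}\right)$. In all cases we obtain $\prod_p\sigma_p(m)\gg m^{-\varepsilon}$ for every $\varepsilon>0$. Together with (4) and Step 1, this proves the proposition. ∎

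## 5. Choosing the cusp

Assume the hypotheses of Theorem 3. Multiplying $\xi$ and the $t_i$ by a positive integer replaces each $E(\xi,t_i)$ by a power. So we may assume that
$$\xi,t_i\in L,\qquad\langle\xi,L\rangle\subset2\mathbb Z,\qquad\langle t_i,L\rangle\subset\mathbb Z .$$
The form is positive definite on $\xi^\perp/\xi$, so the integer matrix $S=(\langle t_i,t_j\rangle)$ is positive definite.

Let $G=SO(V\otimes\mathbb C)$. This is an irreducible variety, and $\Gamma\cap G$ is Zariski dense in it. Put
$$\mathfrak g=\mathfrak{so}(V),\qquad\mathfrak g_{\mathbb Z}=\{X\in\mathfrak g:XL\subset L\},\qquad N_i=\xi\wedge t_i\in\mathfrak g_{\mathbb Z}.$$
The lattice $\mathfrak g_{\mathbb Z}$ is invariant under conjugation by $\Gamma$.

Take $w\in L$ with $\langle w,w\rangle=1$, and put $b=\langle v,w\rangle$. The linear functional
$$\omega(X)=\langle v,Xw\rangle$$
takes integer values on $\mathfrak g_{\mathbb Z}$. For $g\in G$, formula (1) gives
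$$P_g(x):=\Big\langle v,\ gE\Big(\xi,\sum_i x_it_i\Big)g^{-1}w\Big\rangle=b+\lambda_g\cdot x+A_g\,x^TSx, \tag{5}$$
where
$$A_g=-\tfrac12\langle g\xi,v\rangle\langle g\xi,w\rangle$$
and
$$(\lambda_g)_i=\omega(gN_ig^{-1})=\big\langle gt_i,\ \langle g\xi,w\rangle v-\langle g\xi,v\rangle w\big\rangle. \tag{6}$$
For $g\in\Gamma\cap G$, both $A_g$ and $\lambda_g$ are integral, and $P_g(\mathbb Z^r)\subset\langle v,\Gamma w\rangle$.

**Lemma 6.** *The subvariety $\mathcal Z=\{g\in G:\lambda_g=0\}$ has codimension at least two in $G$.*

*Proof.* We work over $\mathbb C$. Let $\mathcal C$ be the variety of nonzero null vectors, which has dimension $n+1$. By Witt's theorem, $g\mapsto g\xi$ maps $G$ onto $\mathcal C$, and all its fibres have the same dimension.

The vectors $v$ and $w$ span a plane $\Pi$. Let $\mathcal C_0=\mathcal C\cap(\Pi\cup\Pi^\perp)$. We have $\dim\Pi=2\le n-1$. The space $\Pi^\perp$ has dimension $n>(n+2)/2$, so it is not totally isotropic. Hence $\dim\mathcal C_0\le n-1$, and the preimage of $\mathcal C_0$ has codimension at least two in $G$.

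It remains to show that $\mathcal Z$ has codimension at least two in the fibre over each $\eta\notin\mathcal C_0$. The vector
$$z=\langle\eta,w\rangle v-\langle\eta,v\rangle w$$
lies in $\eta^\perp$. It is nonzero because $\eta\notin\Pi^\perp$, and it is not a multiple of $\eta$ because $\eta\notin\Pi$. So it has nonzero image $\bar z$ in the nondegenerate $n$-dimensional space $\eta^\perp/\eta$.

The fibre is $G_\eta g_0$, where $g_0\xi=\eta$ and $G_\eta$ is the stabiliser of $\eta$. The group $G_\eta$ maps onto $SO(\eta^\perp/\eta)$. So the orbit of $\bar z$ is
$$Y=\{y\ne0:\langle y,y\rangle=\langle\bar z,\bar z\rangle\},$$
which has dimension $n-1$.

By (6), if $h\in G_\eta$ and $hg_0\in\mathcal Z$, then $h^{-1}\bar z$ is orthogonal to $g_0t_1$ and $g_0t_2$. The orthogonal complement of these two vectors in $\eta^\perp/\eta$ is nondegenerate of dimension $n-2\ge1$. It therefore meets $Y$ in dimension at most $n-3$. The fibres of $h\mapsto h^{-1}\bar z$ all have the same dimension, so the lemma follows. ∎

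The next lemma is a form of an observation of Schinzel; see [BDN].

**Lemma 7.** *Let $f_1,\dots,f_l\in\mathbb Q[s]$ take integer values on $\mathbb Z$ and have no common complex zero. Put $d(s)=\gcd_i f_i(s)$. Then $d(s)=\gcd\{d(s'):s'\in\mathbb Z\}$ for infinitely many $s\in\mathbb Z$.*

*Proof.* There are $h_i\in\mathbb Z[s]$ and a positive integer $R$ with $\sum h_if_i=R$. So $d(s)\mid R$ for all $s$. For each prime $p\mid R$, choose an integer $s_p$ that minimises $\operatorname{ord}_pd(s)$. Every integer $p$-adically close enough to $s_p$ attains the same minimum. The Chinese remainder theorem finishes the proof. ∎

We now come to the main step. Its proof avoids a codimension-two set modulo all but a fixed set of primes by moving along one affine line at a time. This is in the spirit of proofs of arithmetic purity of strong approximation [CLX], but here it is carried out inside the thin group $\Gamma$.

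**Proposition 8.** *There is a positive integer $c$, independent of $w$, with the following property. Every nonempty Zariski open set $O\subset G$ contains an element $g\in\Gamma$ such that the gcd of the entries of $\lambda_g$ divides $c$.*

*Proof.* *Step 1: a chain of subgroups of $\mathfrak g_{\mathbb Z}$.* Put $W_0=\sum_i\mathbb ZN_i$. Given unipotent elements $u_1,u_2,\ldots\in\Gamma$, define
$$W_j=\sum_{s\in\mathbb Z}u_j^sW_{j-1}u_j^{-s}\ \subset\ \mathfrak g_{\mathbb Z}.$$
We claim that $u_1,\dots,u_k$ can be chosen so that $W_k$ has full rank.

Since $\dim V\ge5$, the Lie algebra $\mathfrak g$ is simple. The span of the $\Gamma$-conjugates of $N_1$ is a nonzero ideal, by Zariski density, so it equals $\mathfrak g$.

Suppose that $\mathbb QW_j$ is invariant under conjugation by every $\Gamma$-conjugate of $\exp N_1$. Taking logarithms, it is invariant under bracket with every $\Gamma$-conjugate of $N_1$. It is then an ideal, so it equals $\mathfrak g$. Thus, as long as $W_j$ does not have full rank, some conjugate $u_{j+1}$ of $\exp N_1$ increases the rank. This proves the claim.

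Fix such a chain, and an integer $\kappa\ge1$ with $\kappa\mathfrak g_{\mathbb Z}\subset W_k$. These choices do not involve $w$.

*Step 2: a fixed nonzero value of $\omega$.* Fix $y\in L$ with $h=\langle v,y\rangle\ne0$. Fix an integer $d\ge1$ with $dv\in L$ and $d\langle L,L\rangle\subset\mathbb Z$. Since $\langle w,w\rangle=1$ and $\langle v,v\rangle=0$, we have
$$\omega(w\wedge y)=h-b\langle y,w\rangle,\qquad\omega(v\wedge y)=bh .$$
Hence $X=h\,(w\wedge y)+\langle y,w\rangle\,(v\wedge y)$ satisfies $\omega(X)=h^2$. Also $d^3X\in\mathfrak g_{\mathbb Z}$. Put
$$c=\kappa d^3h^2,$$
which is independent of $w$.

For $g\in\Gamma$, let $c_j(g)\ge0$ be the generator of the subgroup $\omega(gW_jg^{-1})$ of $\mathbb Z$. Since $gW_kg^{-1}\supset\kappa\mathfrak g_{\mathbb Z}$, we have
$$c_k(g)\mid c\qquad\text{for all }g\in\Gamma. \tag{7}$$
By the definition of $W_j$,
$$c_j(g)=\gcd\{c_{j-1}(gu_j^s):s\in\mathbb Z\}. \tag{8}$$
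Finally, $c_0(g)$ is the gcd of the entries of $\lambda_g$.

*Step 3: descent along the chain.* Let $U_j=\{\exp(s\log u_j):s\in\mathbb C\}$. By Lemma 6, the Zariski closure of $\mathcal ZU_j$ has dimension at most $\dim G-1$. So the open sets
$$O_0=O,\qquad O_j=O_{j-1}\setminus\overline{\mathcal ZU_j}\quad(1\le j\le k)$$
are all nonempty. By Zariski density, we may choose $g_k\in\Gamma\cap O_k$.

Suppose that $g_j\in\Gamma\cap O_j$ has been chosen, with $j\ge1$. As $X$ runs through a basis of $W_{j-1}$, consider
$$f_X(s)=\omega\big(g_ju_j^sXu_j^{-s}g_j^{-1}\big).$$
Since $u_j$ is unipotent, these are polynomials in $\mathbb Q[s]$, and they take integer values on $\mathbb Z$. They have no common complex zero, because $W_0\subset W_{j-1}$ and $g_jU_j\cap\mathcal Z=\emptyset$.

By Lemma 7 and (8), infinitely many integers $s$ satisfy $c_{j-1}(g_ju_j^s)=c_j(g_j)$. The condition $g_ju_j^s\in O_{j-1}$ is Zariski open in $s$ and holds at $s=0$, so it excludes only finitely many $s$. We can therefore choose
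$$g_{j-1}=g_ju_j^s\in\Gamma\cap O_{j-1}\qquad\text{with}\qquad c_{j-1}(g_{j-1})=c_j(g_j).$$

After $k$ steps we reach $g_0\in\Gamma\cap O$ with $c_0(g_0)=c_k(g_k)$. By (7), this number divides $c$. ∎

The last lemma lets us vary the minimum (2). This will remove the exceptional square classes when $r=3$.

**Lemma 9.** *The function $A_g$ is not identically zero on $G$. Nor, for any $\alpha\in\mathbb R$, is the function*
$$F_\alpha(g)=\lambda_g^TS^{-1}\lambda_g-4(b-\alpha)A_g .$$

*Proof.* The vectors $g\xi$ span $V\otimes\mathbb C$, so neither $\langle g\xi,v\rangle$ nor $\langle g\xi,w\rangle$ vanishes identically. Since $G$ is irreducible, neither does $A_g$.

The real null vectors in $w^\perp$ span $w^\perp$, and $v\notin\mathbb Rw$. So there is a real null vector $\eta\perp w$ with $\langle\eta,v\rangle\ne0$. Put $\rho=\langle t_1,t_1\rangle^{1/2}$. By Witt's theorem, some real isometry $g$ sends $(\xi,t_1)$ to $(\eta,\rho w)$. Composing, if necessary, with a reflection that fixes $\eta$ and $w$, we may assume that $\det g=1$.

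For this $g$ we have $A_g=0$, while (6) gives $(\lambda_g)_1=-\rho\langle\eta,v\rangle\ne0$. Since $\lambda_g$ is real and $S$ is positive definite, $F_\alpha(g)>0$. ∎

## 6. Proof of Theorem 3

Take $c$ from Proposition 8, put $\Delta=\det S$, and set
$$Q=2\Delta c^3 .$$
This integer does not depend on $w$.

Let $w$ be as in the theorem. If $g\in\Gamma\cap G$ and $A_g\ne0$, then $A_g>0$, because $P_g(\mathbb Z^r)\subset\langle v,\Gamma w\rangle$ is bounded below. By (2), the real minimum of such a $P_g$ equals $\alpha$ exactly when $F_\alpha(g)=0$.

Apply Proposition 8 three times in succession. At the $j$-th application, use the open set
$$\{g:\ A_g\neq0,\ \ F_{\mu_i}(g)\ne0\text{ for all }i<j\},$$
where $\mu_i$ is the minimum of the polynomial obtained at the $i$-th application. This set is nonempty by Lemma 9 and the irreducibility of $G$. We obtain $g_1,g_2,g_3\in\Gamma\cap G$ such that:

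- each $P_{g_j}$ has constant term $b$, and $A_{g_j}>0$;
- the gcd of the entries of each $\lambda_{g_j}$ divides $c$;
- the minima $\mu_1,\mu_2,\mu_3$ are distinct.

Apply Proposition 5 to each $P_{g_j}$, obtaining a linear polynomial $D_j$ and a finite set $T_j$. For all sufficiently large $m\equiv b\pmod Q$, one of the three polynomials represents $m$ at least $m^{r/2-1-\varepsilon}$ times, unless $r=3$ and
$$D_j(m)=\tau_jy_j^2\qquad(\tau_j\in T_j,\ y_j\in\mathbb Z)$$
for all three values of $j$. In that case $(m,Y)=(m,y_1y_2y_3)$ is an integer point on one of finitely many curves
$$\tau_1\tau_2\tau_3\,Y^2=D_1(m)D_2(m)D_3(m).$$
The cubic on the right has the three distinct roots $\mu_1,\mu_2,\mu_3$. By Siegel's theorem [Si], each such curve has finitely many integer points. So this case occurs for only finitely many $m$.

Finally, for $g\in\{g_1,g_2,g_3\}$, formula (1) gives
$$gE\Big(\xi,\sum x_it_i\Big)g^{-1}w\equiv w+\langle g\xi,w\rangle\sum x_i\,gt_i\pmod{\mathbb Q\,g\xi}.$$
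Here $\langle g\xi,w\rangle\ne0$, because $A_g\ne0$. Distinct $x\in\mathbb Z^r$ therefore give distinct vectors of $\Gamma w$. This proves Theorem 3, and with it Theorems 1 and 2. ∎
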